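# Sharp endpoint Kakeya and restriction estimates, and Stein's conjecture for $C^2$ hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kakeya maximal operator has norm $\approx(\log 1/\delta)^{(n-1)/n}$ on $L^n(\mathbb R^n)$ in every dimension. Hence the smallest $\delta$-neighbourhood of a Kakeya set has volume $\approx(\log 1/\delta)^{-(n-1)}$. We prove the endpoint restriction estimate for the paraboloid with the optimal power of the logarithm. We also prove the restriction and reverse square function conjectures for all $C^2$ hypersurfaces with positive definite second fundamental form.

## 1. Results

Throughout, $n=d+1\ge2$ and $p=\frac{2n}{n-1}$, so the exponent dual to $p/2$ is $n$. Let $f^*_\delta(\omega)$ be the supremum of the averages of $|f|$ over tubes of length $1$, radius $\delta$ and direction $\omega$.

**Theorem 1.** For $0<\delta<1/2$,
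$$\|f_\delta^*\|_{L^n(S^{n-1})}\le C_n(\log 1/\delta)^{\frac{n-1}{n}}\|f\|_{L^n(\mathbb R^n)}.$$
In particular, the $\delta$-neighbourhood of every Kakeya set in $\mathbb R^n$ has volume at least $c_n(\log1/\delta)^{-(n-1)}$.

The first bound is attained, up to a constant, by $f=|x|^{-1}1_{\delta<|x|<1}$. The second is attained by the sets of Fernández-Delgado and de la Salle [FS], who predicted that this size is optimal, and of Altaf [Alt].

Let $\psi$ be $C^2$ near $\Omega=[0,1]^d$, with positive definite Hessian. For $x=(x',t)\in\mathbb R^d\times\mathbb R$ put
$$Ef(x)=\int_\Omega e^{i(x'\cdot\xi-t\psi(\xi))}f(\xi)\,d\xi .$$

**Theorem 2.** If $\psi(\xi)=|\xi|^2/2$ and $R\ge2$, then
$$\|Ef\|_{L^p(B_R)}\le C_n(\log R)^{1/p}\|f\|_p .$$

This is also sharp: for a smooth bump $f$ one has $|Ef(x)|^p\approx|x|^{-n}$ for large $x$ in an open cone.

For $R$ a power of $4$, let $\mathcal D_R$ be the set of dyadic subcubes of $\Omega$ of side $R^{-1/2}$. Define
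$$\Gamma(R)=\begin{cases}1&\text{if $\psi$ is quadratic},\\ (\log R)^{C_\psi}&\text{if }\psi\in C^{2,\alpha}\text{ for some }\alpha>0,\\ R^\varepsilon&\text{in general, with any fixed }\varepsilon>0.\end{cases}$$
Implicit constants may depend on $n,\psi,\varepsilon$ and the Lebesgue exponents.

**Theorem 3.** For every such $C^2$ phase $\psi$:

1. $\|Ef\|_{L^p(B_R)}\lesssim\Gamma(R)^{1/2}(\log R)^{1/p}\|f\|_p$.
2. If $F_\theta\in L^2(\mathbb R^n)$ has Fourier support within $R^{-1}$ of $\{(\xi,-\psi(\xi)):\xi\in\theta\}$ for each $\theta\in\mathcal D_R$, then
$$\Big\|\sum_\theta F_\theta\Big\|_p\lesssim(\Gamma(R)\log R)^{1/2}\Big\|\Big(\sum_\theta|F_\theta|^2\Big)^{1/2}\Big\|_p .$$
3. $\|Ef\|_{L^q(\mathbb R^n)}\lesssim\|f\|_p$ for every $q>p$.

Theorem 2 is the quadratic case of part 1. After covering a hypersurface by finitely many graphs, part 3 gives Stein's conjecture exactly as stated in [B+, Conjecture 1.1], in every dimension.

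### Previous work and what is new

For $n=2$, Theorem 1 is due to Córdoba [C] and Theorem 2 to Hörmander [H]. Wang and Zahl [WZ] proved the Kakeya set conjecture in $\mathbb R^3$. In $\mathbb R^4$, Borges, Chan, Chen, Liu, Xi and Zhan [B+] proved restriction for exponents above $2+\frac{200}{251}$ and a Kakeya maximal estimate at dimension $3.054$.

Recent manuscripts of OpenAI go much further. In $\mathbb R^3$ they give the Kakeya maximal bound with loss $\delta^{-\varepsilon}$ [O1] and restriction for smooth positively curved surfaces [O2]. The manuscript [O3] proves local smoothing for the Euclidean wave equation in all dimensions. This implies the Kakeya maximal bound with loss $\delta^{-\varepsilon}$, and restriction for spheres and paraboloids in the open range. Temur [Te] obtained square function estimates for cones and elliptic quadrics.

To my knowledge, two things here are new:

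- the exact order of growth in Theorems 1 and 2, for every $n\ge3$;
- the passage from quadrics to general positively curved hypersurfaces in Theorem 3. For restriction, this is new even for smooth hypersurfaces when $n\ge4$.

I do not obtain the optimal logarithmic power for non-quadratic phases, and indefinite Hessians are not treated.

### Method

We extend each real line to a copy of $\mathbb R^3$. We then majorize a weight by a function that is superharmonic on all these copies and has controlled quaternionic Monge–Ampère mass. This function plays the role of the polynomial in the arguments of Dvir [D] and Arsovski [Ar]. Sections 2 and 3 prove Theorem 1. Section 4 shows that the same function is superharmonic along Schrödinger solutions. Sections 5 and 6 deduce Theorem 3.

Quaternionic Monge–Ampère theory already figures in X. Wang's account [W] of [O3], and I claim no priority for its use in this subject. I did not have the full texts of [O3], [W] and [Te]. The comparison above rests on how they are reported, and some lemmas below may have counterparts there. No result from those papers is used.

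## 2. A plurisubharmonic majorant

Let $V=\operatorname{Im}\mathbb H\cong\mathbb R^3$, with quaternion units $e_1,e_2,e_3$. For $b\in\mathbb R^m$ and $z\in V$, write $bz=(b_1z,\dots,b_mz)\in V^m$. Thus $\mathbb R^m$ sits in $V^m$ as the set of points $xe_1$.

For a real function $u$ on $V^m$, put
$$\nabla_j=\sum_{\alpha=1}^3e_\alpha\frac{\partial}{\partial X_{j\alpha}},\qquad Hu=(\bar\nabla_j\nabla_ku)_{j,k\le m}.$$
This is a Hermitian quaternionic matrix. Its $j$-th diagonal entry is the Laplacian of $u$ in $X_j$. A continuous function $u$ is *plurisubharmonic* (psh) if $q^*(Hu)q\ge0$ as a distribution for every $q\in\mathbb H^m$.

For a real matrix $L$ and a function $\chi$ of one variable,
$$H(u\circ L)=L^T\,(Hu\circ L)\,L,\qquad H\chi(u)=\chi'(u)Hu+\chi''(u)\big(\overline{\nabla_ju}\,\nabla_ku\big)_{j,k}.$$
The last matrix is positive semidefinite. By mollification, the psh class is therefore preserved by translations, averages, locally uniform limits, maxima and real linear substitutions. In particular, if $u$ is psh, then $z\mapsto u(X+bz)$ is subharmonic on $V$ for all $X\in V^m$ and $b\in\mathbb R^m$.

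We use the Moore determinant (see [Al]). It is a real homogeneous polynomial of degree $m$ on Hermitian quaternionic matrices, equal to the product of the $m$ eigenvalues. Let $D(A_1,\dots,A_m)$ be its polarization.

If $C$ has columns $c_1,\dots,c_m\in\mathbb H^m$, then
$$m!\,D(c_1c_1^*,\dots,c_mc_m^*)=\det(CC^*)=|{\det}_{\mathbb R}C|^{1/2},\tag{2.1}$$
where ${\det}_{\mathbb R}$ is the determinant on $\mathbb H^m=\mathbb R^{4m}$. The first equality holds because sums of fewer than $m$ rank-one matrices are singular.

By (2.1) and multilinearity, $D\ge0$ on positive semidefinite matrices. Also, if $I_j$ is the $j$-th diagonal matrix unit and $A'$ is $A$ without its last row and column, then
$$D(I_1,\dots,I_m)=1/m!,\qquad D(A,\dots,A,I_m)=\tfrac1m\det A'.$$

**Lemma 2.1** (cf. [Al]). If $u_0,\dots,u_m\in C^{1,1}_{\rm loc}(V^m)$ and $u_0$ has compact support, then
$$\int u_0\,D(Hu_1,Hu_2,\dots,Hu_m)=\int u_1\,D(Hu_0,Hu_2,\dots,Hu_m).$$

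*Proof.* By cutting off and mollifying, assume all the functions are Schwartz. For $c\in V^m$ we have $He^{i\langle c,X\rangle}=-cc^*e^{i\langle c,X\rangle}$. By Fourier inversion, it suffices to check that (2.1) is unchanged when $c_1$ is replaced by $c_0=-(c_1+\dots+c_m)$. This replacement multiplies $C$ on the right by a real matrix of determinant $-1$. ∎

Write points of $V^n$ as $X=(X',z)$, with $X'\in V^d$. Let $\mathcal U$ be the class of functions $U=-u\ge0$ on $V^n$ such that $u$ is psh, has bounded second derivatives, and tends to $0$ at infinity. Define
$$M(U)=\int_{V^n}\det Hu,\qquad \mathcal E(z)=\int_{V^d}U\,\det\big((Hu)'\big)\,dX'.$$
For a density $\nu$ on $V$, let $\mathcal N\nu=\nu*(4\pi|z|)^{-1}$ be its Newtonian potential.

**Lemma 2.2.** Let $U\in\mathcal U$, and let $\nu,\nu_1,\dots,\nu_d\ge0$ be bounded, compactly supported densities on $V$. Then
$$\int_{V^d}U(X',z)^n\prod_{j\le d}\nu_j(X_j)\,dX'\lesssim\mathcal E(z)\prod_{j\le d}\|\mathcal N\nu_j\|_\infty,\tag{2.2}$$
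$$\int_V\mathcal E\,\nu\lesssim M(U)\,\|\mathcal N\nu\|_\infty.\tag{2.3}$$

*Proof.* We follow Błocki's argument [Bl] from the complex case. By mollification and Fatou's lemma, assume the densities are smooth.

Work either on $V^n$ or on a slice $V^d\times\{z\}$. Let $v\le0$ be smooth, bounded and psh. Let $\mathbf A$ be a list of Hessians of $C^{1,1}$ psh functions that fills the remaining slots of $D$.

Let $k\ge1$, and let $\chi$ be smooth, convex and zero near $0$, with $0\le\chi'(a)\le ka^{k-1}$. Then $\chi(U)$ has compact support and $H\chi(U)\ge-\chi'(U)Hu$. By Lemma 2.1,
$$\int\chi(U)D(Hv,\mathbf A)=\int v\,D(H\chi(U),\mathbf A)\le\|v\|_\infty\int\chi'(U)D(Hu,\mathbf A).$$
Letting $\chi(a)$ increase to $a^k$ gives
$$\int U^kD(Hv,\mathbf A)\le k\|v\|_\infty\int U^{k-1}D(Hu,\mathbf A).\tag{2.4}$$

The function $v_j=-\mathcal N\nu_j(X_j)$ has $Hv_j=\nu_j(X_j)I_j$. Apply (2.4) on the slice to $v_1,\dots,v_d$ in turn, with $k=n,\dots,2$. This gives (2.2). For (2.3), apply (2.4) on $V^n$ with $k=1$, $v=-\mathcal N\nu(z)$ and $\mathbf A=(Hu,\dots,Hu)$. ∎

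From now on $R$ is large, since Theorems 1, 2 and 3(1)–(2) are trivial at bounded scales. Let $w_0\ge0$ have compact support in $\mathbb R^n$, with $\|w_0\|_n\le1$. Put
$$w=w_0*(1+|x|^2)^{-n}.$$
Then $\|w\|_n+\|w\|_\infty\lesssim1$ and $|\nabla w|+|\nabla^2w|\lesssim w$.

**Lemma 2.3.** There is $U\in\mathcal U$ with $M(U)\lesssim1$ and $U\lesssim\log R$ such that
$$U(xe_1+Y)\gtrsim w(x)\log R\qquad(x\in\mathbb R^n,\ Y\in V^n,\ |Y|\le R^{-1/4}).\tag{2.5}$$

*Proof.* Write $X=xe_1+y$, where $y\in\mathbb R^{2n}$ consists of the $e_2$ and $e_3$ components. Let $\rho=(|y|^2+R^{-2})^{1/2}$. Choose a cutoff $0\le\chi\le1$ that equals $1$ for $|y|\le1/4$ and vanishes for $|y|\ge1/2$. Set
$$\gamma(y)=\chi(y)\log\rho^2,\qquad\varphi(X)=w(x)\gamma(y)\le0.$$

On functions of $y$ alone,
$$\bar\nabla_j\nabla_k=(\partial_{j2}+e_1\partial_{j3})(\partial_{k2}-e_1\partial_{k3}),$$
which is four times the complex Hessian. Hence $\det H\gamma=4^nR^{-2}\rho^{-2n-2}$ for $|y|<1/4$. Moreover $|H\gamma|\lesssim\rho^{-2}$ and $H\varphi=wH\gamma+O(w/\rho)$. Therefore
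$$\int|\det H\varphi|\lesssim\int w^n\,dx\int_{|y|\le1/2}\big(R^{-2}\rho^{-2n-2}+\rho^{-2n+1}\big)\,dy\lesssim1.\tag{2.6}$$

We now take an envelope, in the manner of Bedford and Taylor [BT]. Let $\mathcal F$ be the family of psh functions $v\le\varphi$, and let $u=\sup\mathcal F$. The family contains the constant $\min\varphi$. It also contains $-C(1+|X|^2)^{-1/2}$ for large $C$, because
$$H\big(-(1+|X|^2)^{-1/2}\big)=3(1+|X|^2)^{-5/2}\big((1+|X|^2)I-XX^*\big)\ge0.$$
So $U=-u$ satisfies $0\le U\lesssim\log R$ and tends to $0$ at infinity. It satisfies (2.5) because $u\le\varphi$.

*Regularity.* The constants in this paragraph may depend on $\varphi$. If $v\in\mathcal F$, then $v(\cdot+h)-C|h|\in\mathcal F$, so $u$ is Lipschitz. Since $\mathcal F$ is closed under maxima, $u$ is a locally uniform limit of members of $\mathcal F$. Thus $u\in\mathcal F$. It follows that
$$\tfrac12\big(u(\cdot+h)+u(\cdot-h)\big)-C|h|^2\in\mathcal F,$$
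so the real Hessian of $u$ is bounded above. Since $\Delta u=\operatorname{tr}Hu\ge0$, it is also bounded below. Hence $U\in\mathcal U$.

*Mass.* Almost everywhere on $\{u=\varphi\}$ we have $Hu=H\varphi$. At almost every other point $X_0$, the function $u$ has a second-order Taylor polynomial $T$, and $HT\ge0$. Suppose $\det HT>0$. Then
$$\tilde T=T+\eta\,(r^2/2-|X-X_0|^2)$$
is psh for small $\eta>0$. For small $r$, we have $\tilde T<\varphi$ on $B(X_0,r)$ and $\tilde T<u$ near its boundary. Replacing $u$ by $\max(u,\tilde T)$ on this ball gives a member of $\mathcal F$ that exceeds $u$ at $X_0$. This is impossible. So $\det Hu=0$ almost everywhere on $\{u<\varphi\}$, and (2.6) gives $M(U)\lesssim1$. ∎

Except in Proposition 4.1 and Lemma 5.1, which hold more generally, $U$ now denotes this function.

## 3. The Kakeya maximal theorem

**Lemma 3.1.** Let $\Phi\ge0$ be superharmonic on $V$.

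(a) For all $z_0,h\in V$ and $r>0$,
$$\operatorname*{avg}_{|z|\le r}\Phi(z_0+z)\lesssim(1+|h|/r)\,\Phi(z_0+h).$$

(b) Let $J$ be a segment of length $\ell$, let $0<r\le r'\le\ell$, and let $|h|\lesssim r'$. Then
$$\operatorname*{avg}_{q\in J}\operatorname*{avg}_{|z|\le r}\Phi(q+z)\lesssim\frac{\log(2\ell/r)}{\log(2\ell/r')}\operatorname*{avg}_{q\in J}\Phi(q+h).$$

*Proof.* By the Riesz representation theorem, $\Phi$ is a nonnegative constant plus the Newtonian potential of a positive measure. So it suffices to treat $\Phi(z)=|z-\zeta|^{-1}$.

The average of this function over $B(q,r)$ is $\approx(r+|q-\zeta|)^{-1}$, while $\Phi(q+h)\ge(|h|+|q-\zeta|)^{-1}$. This gives (a). For (b), note that
$$\operatorname*{avg}_{q\in J}\frac1{r+|q-\zeta|}\approx\frac1\ell\log\Big(1+\frac{\ell}{r+\operatorname{dist}(\zeta,J)}\Big).$$
Compare this with the same expression for $r'$. The ratio is $O(1)$ if $\operatorname{dist}(\zeta,J)\ge r'$. Otherwise it is $O(\log(2\ell/r)/\log(2\ell/r'))$. ∎

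On $V^d$, let $P_r(X')=c\,r^{-3d}(1+|X'|/r)^{-3d-1}$, normalized to have integral $1$. Let $U_r=P_r*U$, with convolution in $X'$ only. Then $-U_r$ is psh. The corresponding inequalities for the kernels give
$$U_r(X'+Y,z)\le(1+|Y|/r)^{3d+1}U_r(X',z),\qquad P_{r'}*U_r\lesssim U_{r'}\quad(r\le r').\tag{3.1}$$

If $J_1,\dots,J_d\subset V$ are segments of length $\ell\ge r$, each with arclength measure, then
$$\int_{J_1\times\dots\times J_d}U_r(X',z)^n\lesssim\big(\log(2\ell/r)\big)^d\,\mathcal E(z).\tag{3.2}$$
Indeed, by (3.1) we may replace arclength on $J_j$ by its convolution $\nu_j$ with the normalized indicator of an $r$-ball. Then $\|\mathcal N\nu_j\|_\infty\lesssim\log(2\ell/r)$. Now use $U_r^n\le P_r*U^n$, and apply (2.2) to translates of the $\nu_j$.

**Lemma 3.2.** Let $R^{-1}\le r\le R$. Let $\{\theta\}$ be boundedly overlapping axis-parallel cubes in $[-C,C]^d$, with a common side length in $[R^{-1},1]$. Let $a_\theta\in\mathbb R^d$ satisfy $|a_\theta|\lesssim R^2$, and put
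$$\rho_\theta=\operatorname*{avg}_{b\in\theta}\operatorname*{avg}_{|z|\le R}U_r(a_\theta e_1+bz,\,z).$$
Then
$$\sum_\theta|\theta|\rho_\theta^n\lesssim R^{-n}(\log R)^d.$$

*Proof.* Fix $z$ with $R^4\le|z|\le2R^4$. By Lemma 3.1(a),
$$\rho_\theta\lesssim R^3\operatorname*{avg}_{b\in\theta}U_r(a_\theta e_1+bz,z).$$
As $b$ ranges over $\theta$, the point $bz$ ranges over a product of segments of length $\ell\in[R^3,2R^4]$.

The function $U_r$ is superharmonic in each $X_j$. By (3.1), it is comparable to its averages over $r$-balls in $X_j$. Apply Lemma 3.1(b) in each of the $d$ variables, with $r'=R^2$ and $h=-a_{\theta,j}e_1$. The ratio of logarithms is bounded, so the translations disappear:
$$\rho_\theta\lesssim R^3\operatorname*{avg}_{b\in\theta}U_r(bz,z).$$
By Hölder's inequality and (3.2),
$$\sum_\theta|\theta|\rho_\theta^n\lesssim R^{3n}\int_{[-C,C]^d}U_r(bz,z)^n\,db\lesssim R^{3n-4d}(\log R)^d\,\mathcal E(z).$$
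By (2.3), the average of $\mathcal E$ over $R^4\le|z|\le2R^4$ is $O(R^{-4})$. This proves the lemma. ∎

Write $\hat b=(b,1)$ for $b\in\mathbb R^d$.

**Proof of Theorem 1.** By symmetry, consider only the directions $\hat b$ with $b\in[-1,1]^d$. Dilate by $R=1/\delta$, so that the tubes have radius $1$ and length $R$. Let $w_0^*(b)$ be the resulting maximal function of $w_0$. We must show that
$$\int w_0^*(b)^n\,db\lesssim R^{-n}(\log R)^d\|w_0\|_n^n.$$
Each tube lies in one member of a boundedly overlapping family of balls of radius $O(R)$. By summing over this family and translating, we may assume that $w_0$ is supported in $B(0,CR)$ and $\|w_0\|_n=1$.

Tile $[-1,1]^d$ by cubes $\theta$ of side between $1/R$ and $2/R$. For each $\theta$, choose a tube that meets $B(0,CR)$, has slope in $\theta$, and attains at least half of $\sup_\theta w_0^*$. Let its axis meet $\{t=0\}$ at $a_\theta$, so that $|a_\theta|\lesssim R$. For every $b\in\theta$, this tube lies within $O(1)$ of the segment $\{(a_\theta+tb,t):|t|\le C'R\}$. Hence
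$$\sup_\theta w_0^*\lesssim\operatorname*{avg}_{|t|\le C'R}w(a_\theta+tb,t).$$

Put $r=1/R$ and $\Phi_b(z)=U_r(a_\theta e_1+bz,z)$. Then
$$\log R\cdot\sup_\theta w_0^*\lesssim\operatorname*{avg}_{|t|\le C'R}\operatorname*{avg}_{|z|\le r}\Phi_b(te_1+z)\lesssim\log R\cdot\operatorname*{avg}_{|z|\le R}\Phi_b(z).$$
The first inequality follows from (2.5). For the second, apply Lemma 3.1(b) with $r'=R$, average over $|h|\le R$, and apply Lemma 3.1(a).

The logarithms cancel. Averaging over $b\in\theta$ gives $\sup_\theta w_0^*\lesssim\rho_\theta$, and Lemma 3.2 proves the maximal estimate. The volume bound follows by taking $f$ to be the indicator of the $\delta$-neighbourhood. ∎

## 4. Superharmonicity along Schrödinger solutions

Let $f\in L^2(\mathbb R^d)$ have compact support, and let
$$g(x',t)=\int e^{i(x'\cdot\xi-t|\xi|^2/2)}f(\xi)\,d\xi.$$
This is an entire function of $(x',t)$.

Write $z=te_1+\sigma$ with $\sigma\perp e_1$, and suppose $\lambda=|\sigma|>0$. Put $\tilde e_2=\sigma/\lambda$ and $\tilde e_3=e_1\tilde e_2$. The units $e_1,\tilde e_2,\tilde e_3$ multiply like $e_1,e_2,e_3$. Write
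$$X'=x'e_1+y,\qquad y=Y\tilde e_2+Z\tilde e_3,\qquad x',Y,Z\in\mathbb R^d.$$
Define a density of Bargmann type:
$$\begin{aligned}\mu(X',z)&=(\pi\lambda)^{-d}e^{-|y|^2/\lambda}\,|g(x'-iY,t-i\lambda)|^2\\&=(\pi\lambda)^{-d}e^{-|Z|^2/\lambda}\Big|\int e^{i(x'\cdot\xi-t|\xi|^2/2)}e^{-|Y-\lambda\xi|^2/(2\lambda)}f(\xi)\,d\xi\Big|^2.\end{aligned}\tag{4.1}$$
By Plancherel's theorem, $\int\mu\,dX'=(2\pi)^d\|f\|_2^2$.

**Proposition 4.1.** If $u=-U$ is bounded and psh on $V^n$, then
$$\Phi(z)=\int_{V^d}U(X',z)\,\mu(X',z)\,dX'$$
extends to a superharmonic function on $V$.

*Proof.* The function $\Phi$ is bounded, and a line in $\mathbb R^3$ is removable for bounded superharmonic functions. So it suffices to work where $\lambda>0$. By approximation, assume that $0\ne f\in C_c^\infty$ and that $u$ is smooth with bounded derivatives.

In this proof the complex unit $i$ commutes with all quaternions. Quaternionic conjugation (a bar) and the scalar part $\operatorname{Sc}$ are extended complex-linearly. We use $\operatorname{Sc}(AB)=\operatorname{Sc}(BA)$. Complex conjugation is written $(\cdot)^c$. The indices $j,k$ run from $1$ to $d$, and $H_{jk}$ denotes an entry of $Hu$.

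*Step 1: derivatives in $z$.* Expanding the square in (4.1) gives
$$\mu=\iint\mu_{\xi\eta}\,f(\xi)f(\eta)^c\,d\xi\,d\eta,$$
where, with $b=(\xi+\eta)/2$,
$$\mu_{\xi\eta}=(\pi\lambda)^{-d}\exp\Big(i(\xi-\eta)\cdot(x'-tb)-\frac\lambda4|\xi-\eta|^2-\frac{|y-b\sigma|^2}\lambda\Big).$$
Let $\Delta'$ be the Laplacian on $V^d$. Then $\mu_{\xi\eta}$ is obtained from $e^{i(\xi-\eta)\cdot x'}\delta_0(y)$ by translating by $bz$ and applying $e^{\lambda\Delta'/4}$. Since $\Delta_z\lambda=1/\lambda$, it follows that
$$\partial_{z_\alpha}\mu_{\xi\eta}=L_\alpha\mu_{\xi\eta},\qquad\Delta_z\mu_{\xi\eta}=\Big(\sum_\alpha L_\alpha^2+\frac{\Delta'}{4\lambda}\Big)\mu_{\xi\eta},$$
where
$$L_\alpha=-\sum_jb_j\frac{\partial}{\partial X_{j\alpha}}+\frac14(\partial_{z_\alpha}\lambda)\Delta'.$$

*Step 2: integration by parts.* Fix $z$ and set
$$K_j=b_j+\tfrac14\nabla_j\tilde e_2=b_j+\tfrac14\big(\tilde e_3\partial_{x_j}-\partial_{Y_j}-e_1\partial_{Z_j}\big).$$
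Because $\sum_j\nabla_j^2=-\Delta'$, we have
$$\sum_\alpha e_\alpha L_\alpha=-\sum_j\nabla_jK_j,\qquad\sum_\alpha L_\alpha^2=\operatorname{Sc}\sum_{j,k}\bar\nabla_k\nabla_jK_j\bar K_k.$$
The second identity follows by multiplying the first by its conjugate.

For an operator $A$ of the above kind, write
$$[A]=\iint(A\mu_{\xi\eta})f(\xi)f(\eta)^c\,d\xi\,d\eta.$$
This is a Schwartz function of $X'$. The product rule and integration by parts in $X'$ give
$$-\Delta\Phi=\int\operatorname{Sc}\Big(H_{nn}\,\mu+2\sum_jH_{nj}[K_j]+\sum_{j,k}H_{kj}\Big[K_j\bar K_k+\frac{\delta_{jk}}{4\lambda}\Big]\Big)dX'.\tag{4.2}$$

*Step 3: the coefficients have rank one.* Let $\Pi_\pm=(1\pm i\tilde e_3)/2$. These are complementary idempotents, and $\bar\Pi_\pm=\Pi_\mp$. Direct differentiation gives $K_j\mu_{\xi\eta}=(c_j+a_j)\mu_{\xi\eta}$, where
$$c_j=\frac{b_j}2+\frac{i\tilde e_3(\xi_j-\eta_j)}4=\frac{\xi_j\Pi_++\eta_j\Pi_-}2,\qquad a_j=\frac{Y_j+e_1Z_j}{2\lambda}.$$
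Moreover,
$$-\tfrac14(\partial_{Y_j}+e_1\partial_{Z_j})\bar a_k=-\frac{\delta_{jk}}{4\lambda}.$$
This cancels the extra diagonal term in (4.2) exactly:
$$\Big(K_j\bar K_k+\frac{\delta_{jk}}{4\lambda}\Big)\mu_{\xi\eta}=(c_j+a_j)(\bar c_k+\bar a_k)\,\mu_{\xi\eta}.$$

Next,
$$c_j\bar c_k=\tfrac14(\xi_j\eta_k\Pi_++\eta_j\xi_k\Pi_-).$$
Thus both $c_j+a_j$ and $(c_j+a_j)(\bar c_k+\bar a_k)$ are affine in $\xi$ and affine in $\eta$ separately.

By (4.1), $\mu_{\xi\eta}$ factors as $B_\xi B_\eta^c$, with $\mu=|\int B_\xi f\,d\xi|^2$. By analyticity, $\mu\ne0$ for almost every $X'$. At such a point put
$$\beta=\frac{\int\xi B_\xi f(\xi)\,d\xi}{\int B_\xi f(\xi)\,d\xi}\in\mathbb C^d.$$
Integrating a separately affine function of $(\xi,\eta)$ against $\mu_{\xi\eta}f(\xi)f(\eta)^c$ gives its value at $(\beta,\beta^c)$, multiplied by $\mu$. At $(\beta,\beta^c)$, the quantity $c_j+a_j$ becomes the ordinary quaternion
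$$q_j=\tfrac12(\operatorname{Re}\beta_j-\tilde e_3\operatorname{Im}\beta_j)+a_j\in\mathbb H.$$
The two brackets in (4.2) are therefore $q_j\mu$ and $q_j\bar q_k\mu$. With $q_n=1$, we obtain
$$-\Delta\Phi=\int q^*(Hu)q\;\mu\,dX'\ge0.\qquad∎$$

## 5. A weighted inequality

For $s>0$, $x\in\mathbb R^n$ and $b\in\mathbb R^d$, define
$$W_s(x,b)=\operatorname*{avg}_{|z|\le s}U_{\sqrt s}(xe_1+\hat bz).$$
By (3.1) and Lemma 3.1(a),
$$W_s\big(x+(h,0)+t\hat b,\,b'\big)\lesssim\Big(1+\frac{|h|}{\sqrt s}+\sqrt s\,|b-b'|\Big)^{3d+1}\Big(1+\frac{|t|}s\Big)W_s(x,b).\tag{5.1}$$

The next lemma passes from one scale to a larger one with the same function $U$ on both sides. This is what allows iteration on a general hypersurface.

**Lemma 5.1.** Let $U\ge0$ be bounded, with $-U$ psh. Let $Q$ be a real quadratic polynomial whose Hessian has eigenvalues $\approx1$. Let $0<s\le T\le\ell$, and put
$$\Lambda=\frac{\log(2\ell/s)}{\log(2\ell/T)}.$$
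Let the points $\xi_\theta$ be $\gtrsim T^{-1/2}$-separated and lie within $O(s^{-1/2})$ of $\xi_0$. Suppose that $g_\theta$ solves $\partial_tg_\theta=-iQ(D)g_\theta$, with $L^2$ data whose frequencies lie within $O(T^{-1/2})$ of $\xi_\theta$. Then for every interval $I$ of length $\ell$,
$$\int_{\mathbb R^d\times I}\Big|\sum_\theta g_\theta\Big|^2W_s(x,\nabla Q(\xi_0))\,dx\lesssim\Lambda\sum_\theta\int_{\mathbb R^d\times I}|g_\theta|^2\,W_T(x,\nabla Q(\xi_\theta))\,dx.$$

*Proof.* Let $B=(D^2Q)^{1/2}$, and change variables by
$$x'=\sqrt s\,B\tilde x'+s\tilde t\,\nabla Q(\xi_0),\qquad t=s\tilde t,\qquad\xi=\xi_0+s^{-1/2}B^{-1}\tilde\xi.$$
Apply the same real linear substitution to the argument of $U$. It preserves the psh class and changes the rescaled kernels $P_r$ only by bounded factors. After removing a modulation, we may therefore assume $s=1$, $\xi_0=0$ and $Q=|\xi|^2/2$. All frequencies are now $O(1)$.

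Let $g=\sum g_\theta$, and let $\Phi=\int U_1\mu\,dX'$ as in Proposition 4.1.

*Near the axis.* Let $z=t_1e_1+\sigma$, with $|z|\le1$ and $\lambda=|\sigma|>0$. We claim that
$$\int|g(x',t)|^2\,U_1(x'e_1,te_1+z)\,dx'\lesssim\Phi(te_1+z).\tag{5.2}$$
Suppose $|y|\le\sqrt\lambda$. Then $g(\cdot,t)$ is obtained from $g(\cdot-iY,t+t_1-i\lambda)$ by the multiplier $e^{-Y\cdot\xi+(\lambda+it_1)|\xi|^2/2}$, which we may multiply by a fixed cutoff. The resulting kernel is uniformly Schwartz. By Cauchy–Schwarz and (3.1), the left side of (5.2) is
$$\lesssim\int|g(x'-iY,t+t_1-i\lambda)|^2\,U_1(x'e_1+y,te_1+z)\,dx'.$$
Averaging over $|y|\le\sqrt\lambda$ proves (5.2).

Now average (5.2) in $z$, integrate over $t\in I$, and apply Lemma 3.1(b). For every $|h|\le T$,
$$\int_{\mathbb R^d\times I}|g|^2W_1(x,0)\,dx\lesssim\Lambda\int_I\Phi(te_1+h)\,dt.\tag{5.3}$$

*Far from the axis.* Take $h=t_1e_1+\sigma$ with $|h|\le T$ and $\lambda=|\sigma|\ge T/2$. At the point $te_1+h$, the integral in the second line of (4.1) equals $\sum_\theta k_\theta*g_\theta(\cdot,t)$, where
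$$\hat k_\theta(\xi)=e^{-it_1|\xi|^2/2-|Y-\lambda\xi|^2/(2\lambda)}\,\chi\big(\sqrt T(\xi-\xi_\theta)\big)$$
and $\chi$ is a fixed cutoff. For every $N$,
$$|k_\theta(v)|\lesssim_NT^{-d/2}\Big(1+\frac{|v-t_1\xi_\theta|}{\sqrt T}\Big)^{-N}\Big(1+\frac{|Y-\lambda\xi_\theta|}{\sqrt T}\Big)^{-N}.$$
The points $\lambda\xi_\theta$ are $\gtrsim\sqrt T$-separated, so $\sum_\theta\|k_\theta\|_1\lesssim1$. Cauchy–Schwarz gives
$$\mu(X',te_1+h)\lesssim\sum_\theta\int|g_\theta(a,t)|^2\,P_{\sqrt T}(X'-ae_1-\xi_\theta h)\,da.$$
By (3.1),
$$\Phi(te_1+h)\lesssim\sum_\theta\int|g_\theta(a,t)|^2\,U_{\sqrt T}(ae_1+\xi_\theta h,\,te_1+h)\,da.$$
The permitted $h$ fill a fixed proportion of the ball $|h|\le T$. Averaging (5.3) over them proves the lemma. ∎

Return to the function $U$ of Lemma 2.3 and to a general phase $\psi$. For a dyadic cube $\tau\subset\Omega$, let $\xi_\tau$ be its centre and put $b_\tau=\nabla\psi(\xi_\tau)$. Call a family $(F_\theta)_{\theta\in\mathcal D_R}$ in $L^2(\mathbb R^n)$ *admissible* if each $F_\theta$ has Fourier support within $2/R$ of $\{(\xi,-\psi(\xi)):\xi\in\theta\}$.

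**Proposition 5.2.** For every admissible family,
$$\int\Big|\sum_\theta F_\theta\Big|^2w_0\lesssim\Gamma(R)\sum_\theta\int|F_\theta|^2\,W_R(x,b_\theta)\,dx.$$

*Proof.* We iterate quadratic approximations, in the spirit of Pramanik and Seeger [PS].

Let $s\in[1/R,R]$ be an integer power of $4$, and put $\mathcal D_s=\{\Omega\}$ if $s\le1$. Set
$$F_\tau=\sum_{\theta\subset\tau}F_\theta,\qquad\|F\|_{(s)}^2=\sum_{\tau\in\mathcal D_s}\int|F_\tau|^2\,W_s(x,b_\tau)\,dx.$$
Let $A(s)$ be the least constant such that $\|F\|_{(s)}^2\le A(s)\|F\|_{(R)}^2$ for all admissible families. Then $A(R)\le1$.

Since $F_\Omega$ has bounded Fourier support, $\int|F_\Omega|^2w_0\lesssim\int|F_\Omega|^2w$. By (2.5), $W_{1/R}(x,b_\Omega)\gtrsim w(x)\log R$. So it suffices to prove
$$A(1/R)\lesssim\Gamma(R)\log R.\tag{5.4}$$

*One step.* Suppose that $\max(s,1)\le T\le\ell\le R$, with $T$ a power of $4$, and that
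$$|D^2\psi(\xi)-D^2\psi(\xi_\tau)|\le C_1\frac{\max(s,1)}\ell\qquad(\xi\in\tau\in\mathcal D_s).\tag{5.5}$$
We claim that
$$A(s)\lesssim_{C_1}\Lambda\,A(T),\qquad\Lambda=\frac{\log(2\ell/s)}{\log(2\ell/T)}.\tag{5.6}$$

Let $Q_\tau$ be the quadratic Taylor polynomial of $\psi$ at $\xi_\tau$. By (5.5), on $\tau$ we have
$$|\psi-Q_\tau|\lesssim\ell^{-1},\qquad|\nabla\psi-\nabla Q_\tau|\lesssim\ell^{-1/2}.\tag{5.7}$$
For $\theta\subset\tau$, define
$$F^{(k)}_\theta=\big(\ell(\partial_t+iQ_\tau(D))\big)^kF_\theta.$$
Each family $F^{(k)}$ is admissible.

The Fourier support of $F_\theta$ lies in the box
$$|\xi-\xi_\theta|\lesssim R^{-1/2},\qquad|\omega+\psi(\xi_\theta)+b_\theta\cdot(\xi-\xi_\theta)|\lesssim R^{-1}.$$
In normalized coordinates on this box, (5.7) shows that the polynomial $\ell(\omega+Q_\tau(\xi))$ has bounded coefficients. So $\ell(\partial_t+iQ_\tau(D))$ acts on $F_\theta$ by convolution with an $L^1$-normalized kernel that decays rapidly away from a tube of radius $\sqrt R$, length $R$ and direction $\hat b_\theta$. By (5.1),
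$$\|F^{(k)}\|_{(R)}\le C^k\|F\|_{(R)}.\tag{5.8}$$

Partition the time axis into intervals $I$ of length $\ell$, and choose $t_0\in I$. For $\tau'\in\mathcal D_T$ with $\tau'\subset\tau$, put
$$g^k_{\tau'}(t)=e^{-i(t-t_0)Q_\tau(D)}F^{(k)}_{\tau'}(t_0).$$
The $L^2$-valued function $t\mapsto e^{itQ_\tau(D)}F_{\tau'}(t)$ is entire. Taylor expansion about $t_0$ and about $t$ gives, respectively,
$$F_\tau(t)=\sum_{k\ge0}\frac1{k!}\Big(\frac{t-t_0}\ell\Big)^k\sum_{\tau'\subset\tau}g^k_{\tau'}(t),\qquad g^k_{\tau'}(t)=\sum_{j\ge0}\frac1{j!}\Big(\frac{t_0-t}\ell\Big)^jF^{(j+k)}_{\tau'}(t).$$
Apply Lemma 5.1 on $I$ to $\sum_{\tau'}g^k_{\tau'}$. By (5.1) and (5.7), we may replace $\nabla Q_\tau(\xi_{\tau'})$ by $b_{\tau'}$ in $W_T$. Sum over $I$ and $\tau$ using Minkowski's inequality, and then apply (5.8):
$$\|F\|_{(s)}\lesssim\Lambda^{1/2}\sum_{j,k\ge0}\frac{\|F^{(j+k)}\|_{(T)}}{j!\,k!}\lesssim(\Lambda A(T))^{1/2}\|F\|_{(R)}.$$
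This proves (5.6).

*Iteration.* If $\psi$ is quadratic, take $s=1/R$ and $T=\ell=R$. This gives (5.4).

Otherwise, fix a large power $s_0$ of $4$. Taking $s=1/R$ and $T=\ell=s_0$ gives
$$A(1/R)\lesssim_{s_0}A(s_0)\log R.$$
It remains to show $A(s_0)\lesssim\Gamma(R)$.

Suppose $\psi\in C^2$, and fix a large power $K$ of $4$. By uniform continuity of $D^2\psi$, condition (5.5) holds with $C_1=1$ and $T=\ell=\min(Ks,R)$ whenever $s\ge s_0(K)$. Hence
$$A(s_0)\le(C\log K)^{1+\log R/\log K},$$
with $C$ independent of $K$. This is $O(R^\varepsilon)$ when $K$ is large.

Suppose $\psi\in C^{2,\alpha}$. Then (5.5) holds for $\ell\le s^{1+\alpha/2}$. As long as $s^{1+\alpha/2}\le R$, take $\ell=s^{1+\alpha/2}$ and $T\approx s^{1+\alpha/4}$, so that $\Lambda\lesssim1$. There are $O(\log\log R)$ such steps. A final step with $T=\ell=R$ costs $O(\log R)$. Hence $A(s_0)\lesssim(\log R)^{C_\psi}$. ∎

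## 6. Proofs of Theorems 2 and 3

Fix a Schwartz function $\zeta$ with Fourier support in the unit ball, such that $|\zeta|\ge1$ on the unit ball.

### Part 1 and Theorem 2

We may take $R$ to be a power of $4$. By modulating $f$, we may centre $B_R$ at the origin. The family $F_\theta=\zeta(x/R)E(f1_\theta)$ is admissible. By duality and Proposition 5.2, it suffices to prove
$$\sum_\theta\int|F_\theta|^2W_R(x,b_\theta)\,dx\lesssim(\log R)^{d/n}\|f\|_p^2,\tag{6.1}$$
because $d/n=2/p$.

Put
$$\rho_\theta^*=\sup_{|a|\le CR^2}W_R((a,0),b_\theta).$$
Since $\nabla\psi$ is bi-Lipschitz on $\Omega$, the cubes of side $R^{-1/2}$ centred at the points $b_\theta$ have bounded overlap. By (5.1), $W_R(x,b)\approx W_R(x,b_\theta)$ for $b$ in such a cube. Lemma 3.2 with $r=\sqrt R$ therefore gives
$$\sum_\theta|\theta|(\rho_\theta^*)^n\lesssim R^{-n}(\log R)^d.$$

For $|x|\le R^2$, (5.1) gives $W_R(x,b_\theta)\lesssim(1+|t|/R)\rho_\theta^*$. The region $|x|>R^2$ contributes $O(\|f\|_2^2)$ to (6.1), because $W_R\lesssim\log R$ and $\zeta$ decays rapidly. By Plancherel's theorem in $x'$ and Hölder's inequality, the remaining contribution is
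$$\lesssim R\sum_\theta\rho_\theta^*\int_\theta|f|^2\le R\Big(\sum_\theta|\theta|(\rho_\theta^*)^n\Big)^{1/n}\|f\|_p^2\lesssim(\log R)^{d/n}\|f\|_p^2.\qquad∎$$

### Part 2

By Lemma 3.1(a) and (3.1), for every $\theta$,
$$W_R(x,b_\theta)\lesssim W^*(x):=\operatorname*{avg}_{|z|\le1}U_{\sqrt R}(x'e_1,te_1+z).$$
Consider any axis-parallel cube of side $R$, with time interval $I$. By (3.2) and (2.3), the integral of $(W^*)^n$ over this cube is
$$\lesssim(\log R)^d\int_I\operatorname*{avg}_{|z|\le1}\mathcal E(te_1+z)\,dt\lesssim(\log R)^n.$$

Let $B=B(x_0,R)$ and $\zeta_B(x)=\zeta((x-x_0)/R)$. Then $\|\zeta_BW^*\|_n\lesssim\log R$. Apply Proposition 5.2 to the admissible family $\zeta_BF_\theta$. Duality and Hölder's inequality give
$$\Big\|\sum_\theta F_\theta\Big\|_{L^p(B)}^2\lesssim\Gamma(R)\log R\,\Big\|\,|\zeta_B|\sum_\theta|F_\theta|^2\Big\|_{p/2}.$$
Raise this to the power $p/2$ and sum over a boundedly overlapping cover of $\mathbb R^n$ by balls $B$. ∎

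### Part 3

This is Tao's $\varepsilon$-removal argument [Ta]. We include it to show that $C^2$ regularity suffices.

Let $\|f\|_p=1$, so that $|Ef|\le1$. Let $0<\kappa<1$, and let $\mathcal X$ be a $1$-separated set of $N$ points at which $|Ef|>\kappa$. It suffices to show that $N\lesssim_\eta\kappa^{-p-\eta}$ for every $\eta>0$. We may assume that $N$ is large and $N\ge1/\kappa$. Put $A=12d+2$.

*Sparse balls.* Let $r\ge N$, and let $\{x_j\}$ be an $r^A$-separated set of at most $N$ points. We claim that
$$\sum_j\#\big(\mathcal X\cap B(x_j,r)\big)\lesssim_\varepsilon r^\varepsilon\kappa^{-p}.\tag{6.2}$$

Write $\mathrm e_x(\xi)=e^{i(x'\cdot\xi-t\psi(\xi))}$. Let $\phi$ be a smooth probability bump of width $r^{-3}$, and put $T_jf=(\mathrm e_{x_j}f1_\Omega)*\phi$. These functions are supported in a slightly larger cube, on which we define $E$ by the same formula and part 1 still holds. For $|x|\le r$,
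$$|Ef(x_j+x)-ET_jf(x)|\lesssim r^{-2},$$
which is less than $\kappa/2$. Since $ET_jf$ has bounded Fourier support, part 1, applied on all balls of radius $r$, gives
$$\kappa^p\,\#\big(\mathcal X\cap B(x_j,r)\big)\lesssim r^\varepsilon\|T_jf\|_p^p.$$

For $j\ne k$, the kernel of $T_jT_k^*$ is $O(r^{6d}|x_j-x_k|^{-1/2})=O(1/N)$. This follows from van der Corput's lemma in one frequency variable. Use the second derivative test if the time component of $x_j-x_k$ is $\gtrsim|x_j-x_k|$, and the first derivative test otherwise. The first derivative is monotone by convexity of $\psi$.

It follows that $\sum_j\|T_jh\|_2^2\lesssim\|h\|_2^2$ for all $h$. Interpolating with $\sup_j\|T_jh\|_\infty\le\|h\|_\infty$ gives $\sum_j\|T_jf\|_p^p\lesssim1$. This proves (6.2).

*Choice of scale.* Fix an integer $K$ and put $r_k=N^{A^k}$. For each $x\in\mathcal X$, there is $0\le k<K$ such that
$$\#\big(\mathcal X\cap B(x,r_{k+1})\big)\le N^{1/K}\,\#\big(\mathcal X\cap B(x,r_k)\big).$$
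By pigeonholing, there is $\mathcal X'\subset\mathcal X$ with $\#\mathcal X'\gtrsim N/(K\log N)$ on which $k$ is constant and $\#(\mathcal X\cap B(x,r_k))\in[m,2m)$ for some $m$.

A maximal $r_{k+1}$-separated subset of $\mathcal X'$ has at least $\#\mathcal X'/(2mN^{1/K})$ points. Applying (6.2) to it with $r=r_k$ gives
$$\frac{N^{1-1/K}}{K\log N}\lesssim_\varepsilon\kappa^{-p}N^{\varepsilon A^K}.$$
Choose $K$ large and then $\varepsilon$ small. This gives $N\lesssim_\eta\kappa^{-p-\eta}$ and completes the proof. ∎
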